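\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1 Step}:}

\begin{document}

\title{Sharp Bounds for Dilatations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the least normalized entropy of a pseudo-Anosov map on a surface of genus $g\ge2$ with $n$ punctures, up to a universal additive constant. In particular the least entropy is comparable to $\log(2+n/g)/(g+n)$ for all $g$ and $n$, and it is asymptotic to $\log(n)/n$ when $g$ is fixed.
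\end{abstract}

\maketitle

\section{Introduction}

Let $S=S_{g,n}$ denote the orientable surface of genus $g$ with $n$ punctures, so that $\chi(S)=2-2g-n$. Mapping classes of $S$ preserve the orientation and may permute the punctures. A pseudo-Anosov class has a dilatation $\lambda>1$, and $\log\lambda$ is its entropy. We write $l_{g,n}$ for the least entropy that occurs on $S$. This is also the length of the shortest closed Teichm\"uller geodesic in moduli space. Penner \cite{Penner} showed that $l_{g,0}$ is comparable to $1/g$, and that in general
\begin{equation}\label{penner}
l_{g,n}\ \ge\ \frac{\log 2}{12g-12+4n}\ \ge\ \frac{\log 2}{6|\chi(S)|}.
\end{equation}
Tsai \cite{Tsai} discovered that for fixed $g\ge2$ the true order is $\log(n)/n$. The constant in her lower bound decays super-exponentially with $g$, and Yazdi \cite{Y1} reduced this loss to a polynomial one.

\begin{thm}[Yazdi]\label{yazdi}
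For every $\alpha>0$ there is $C>0$ such that for all $g\ge2$ and $n\ge0$
\[ l_{g,n}\ge \frac{C}{g^{2+\alpha}}\,\frac{\log|\chi(S)|}{|\chi(S)|}. \]
\end{thm}

\noindent He conjectured that $g^{2+\alpha}$ can be replaced by $g$, and he asked how $l_{g,n}$ behaves as a function of both variables. The answer turns out to involve the arithmetic of $g$ and $n$. Let $d_{g,n}$ be the largest divisor of $g-1$ that is coprime to $n$. Let $W$ be the Lambert function, defined for $x\ge0$ by $W(x)e^{W(x)}=x$. Recall that $W(x)=\log x-\log\log x+o(1)$ as $x\to\infty$.

\begin{thm}\label{main}
There is a constant $C$ such that for all $g\ge2$ and $n\ge0$
\[ \Big|\ |\chi(S)|\,l_{g,n}-\min\Big\{W\Big(\frac{n}{d_{g,n}}\Big),\ 2W\Big(\frac ng\Big)\Big\}\ \Big|\le C. \]
\end{thm}

\noindent The minimum lies between $W(n/g)$ and $2W(n/g)$. Together with \eqref{penner} this gives the order of magnitude in the whole $(g,n)$ plane.

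\begin{cor}\label{order}
There is a constant $C>0$ such that for all $g\ge2$ and $n\ge0$
\[ \frac1C\,\frac{\log(2+n/g)}{g+n}\ \le\ l_{g,n}\ \le\ C\,\frac{\log(2+n/g)}{g+n}. \]
\end{cor}

\noindent Since $\log|\chi(S)|\le\log g+\log(2+n/g)$, the factor $g^{2+\alpha}$ in Theorem \ref{yazdi} can be replaced by $\log g$. This proves Yazdi's conjecture in a stronger form. We also obtain the leading constant in Tsai's theorem, which answers a question of Kin and Takasawa \cite[Question 1.2]{KT}.

\begin{cor}\label{limit}
For fixed $g\ge2$ we have $n\,l_{g,n}=\log n-\log\log n+O_g(1)$. In particular $n\,l_{g,n}/\log n\to1$ as $n\to\infty$.
\end{cor}

\noindent Both terms of the minimum are needed. For example, along $n=g(g-1)$ the ratio $l_{g,n+1}/l_{g,n}$ tends to $1/2$.

The proof goes as follows. As in the work of Tsai and Yazdi, we start from a fixed point of negative index of a small power of the map. Nielsen theory provides one for a power at most $12g-12$. We then study the singularities that are visible from this point in the flat metric. They form a staircase with very small steps, and following one step until it returns gives the lower bound $W(n/g)-O(1)$. If the normalized entropy is much less than $2W(n/g)$, the staircases force the surface to be a necklace of $d$ pieces, with the punctures streaming through it one at a time. Counting punctures modulo $d$ shows that $d$ is coprime to $n$, and an intersection count gives the bound $W(n/d)-O(1)$. The matching examples are built in the appendix, by removing curves from the fibers of a surface bundle and fibering the result in a different way.

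\section{Background}

Throughout, $g\ge2$ and $K=12g-12$. For a pseudo-Anosov map $f$ of $S_{g,n}$ with dilatation $\lambda$ we put
\[ h=\log\lambda,\qquad \epsilon=\lambda^K-1. \]

\subsection{Thurston--Nielsen theory}
We refer to \cite{FM,ThS}. We regard $f$ as a homeomorphism of the closed surface $\Sigma$ of genus $g$, with the punctures as marked points. There is a singular flat metric in which $f$ stretches the horizontal direction by $\lambda$ and shrinks the vertical direction by $\lambda$. A point \textbf{with $m$ prongs} has cone angle $m\pi$, and it emits $m$ horizontal and $m$ vertical rays, called prongs. It is singular if $m\ne2$. The value $m=1$ occurs only at punctures, and $\sum(m-2)=4g-4$.

Define the \textbf{weight} of a point to be $\max\{m-2,0\}$, plus one if the point is a puncture with $m\ge2$. Then
\begin{equation}\label{weight}
\text{the total weight is } n+4g-4\le n+K.
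\end{equation}
Under iteration of $f$, lengths of homotopy classes of curves grow at exponential rate at most $h$. This remains true after some punctures are filled in. So filling in punctures does not increase the dilatation.

\subsection{Previous bounds for dilatations}
Besides Theorem \ref{yazdi}, the following was known for $g\ge 2$. There is an upper bound of order $g\log|\chi(S)|/|\chi(S)|$ \cite{Tsai,Y1}. The order of $l_{g,n}$ is $1/g$ along each ray of rational slope, with constants depending on the ray \cite{Val}. It is also $1/g$ for fixed $n$, and uniformly in a region $g\ge Cn\log^2n$ \cite{Y2}. Kin and Takasawa \cite{KT} proved $\limsup_n n\,l_{g,n}/\log n\le2$ for infinitely many $g$. Dimitrov's proof of the Schinzel--Zassenhaus conjecture \cite{Dim} improves one of the two cases in \cite{Y1}, but not the cyclotomic case, which is responsible for the exponent $2+\alpha$.

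\subsection{Rectangles}
The prongs at a point cut its neighborhood into $2m$ \textbf{quadrants}. A quadrant $q$ is bounded by a horizontal prong $U(q)$ and a vertical prong $V(q)$. It is \textbf{positive} if $V(q)$ follows $U(q)$ counterclockwise, and \textbf{negative} otherwise. The map $f$ preserves signs. All quadrants at a point have the same period under $f$. If this period is at most $K$, we call the point and its quadrants \textbf{short}.

Let $\cS$ be the finite set of points that are singular or short. No horizontal or vertical segment has both ends in $\cS$, because powers of $f^{\pm1}$ would make it arbitrarily small.

Let $q$ be a quadrant at a point of $\cS$. A pair $(x,y)$ of positive numbers is \textbf{free} for $q$ if there is an immersed rectangle of width $x$ and height $y$, with one vertex in the quadrant $q$, whose interior misses $\cS$. A free pair is a \textbf{corner} of $q$ if the opposite vertex lies in $\cS$. Its area is $xy$ and its slope is $y/x$. The segment joining the two vertices is called a \textbf{diagonal}, and it has the same sign at both ends. We use the following standard facts.
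\begin{itemize}
\item[(R1)] A pair $(x,y)$ is free if and only if there is no corner $(x',y')$ with $x'<x$ and $y'<y$.
\item[(R2)] The corners of $q$ form a nonempty closed discrete subset of $(0,\infty)^2$. Of two corners, the one of smaller slope is strictly wider and strictly lower.
\item[(R3)] The map $(x,y)\mapsto(\lambda x,y/\lambda)$ takes the corners of $q$ to those of $f(q)$.
\item[(R4)] If two diagonals cross at an interior point, then the rectangle of the flatter one passes through the other rectangle, from one vertical side to the other.
\end{itemize}
Corners exist because leaves are dense, and (R4) holds because neither rectangle contains an end of the other diagonal in its interior. The diagonals are the edges of Agol's veering triangulation \cite{Agol} in Gu\'eritaud's description \cite{Gue}. Staircases of corners at periodic points also appear, for another purpose, in \cite{PS}.

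\subsection{Fixed point indices}
A fixed point of $f^j$ with $m$ prongs has index $1-m$ if its prongs are fixed, and index $1$ otherwise. So for $j\le K$ every fixed point of negative index is short. We use the following result of Jiang, Wang and Zhang \cite[Theorem 1.1]{JWZ}; see also \cite{JG}.

\begin{thm}[Jiang--Wang--Zhang]
The index of a fixed point class of a homeomorphism of $\Sigma$ is at most the Euler characteristic of the covering of $\Sigma$ associated to the fixed subgroup of the class.
\end{thm}

Call a compact subsurface $Y\subset\Sigma$ \textbf{large} if it is nonempty and each component is $\pi_1$-injective and has negative Euler characteristic. Isotopies in $\Sigma$ ignore the punctures.

\begin{lem}\label{index}
If $f^j$ is isotopic to a map that is the identity on a large subsurface $Y$, then the negative indices of fixed points of $f^j$ add up to at most $\chi(Y)$.
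\end{lem}

\begin{proof}
The components of $Y$ that belong to one fixed point class lift disjointly to the associated covering. So the index of that class is at most the sum of their Euler characteristics. Indices of classes are homotopy invariant.
\end{proof}

\begin{lem}\label{piece}
Suppose $\epsilon<1$. Let $\varphi$ be isotopic to $f$ and preserve a large subsurface $Y$. Then for some $1\le j\le K$, an isotopy supported in $Y$ makes $\varphi^j$ the identity on a large subsurface of $Y$. In particular there is a short point with at least two prongs.
\end{lem}

\begin{proof}
Take a piece $Y_0$ of the Thurston--Nielsen decomposition of $\varphi|_Y$, with return time $i$. Then $i|\chi(Y_0)|\le2g-2$. If the return map were pseudo-Anosov, \eqref{penner} would give $ih\ge\log2/(6|\chi(Y_0)|)$, and so $\lambda^K\ge2$. Hence the return map is periodic.

Its order is at most $6|\chi(Y_0)|$. If $Y_0$ has boundary, this is because the quotient orbifold has Euler characteristic at most $-1/6$. If $Y_0=\Sigma$, it follows from Wiman's bound $4g+2$. This gives $j\le K$. For the last claim take $Y=\Sigma$ and apply Lemma \ref{index}.
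\end{proof}

\subsection{Fibered cones}\label{cones}
Let $N$ be a hyperbolic $3$-manifold of finite volume, viewed as a compact manifold with torus boundary. A class in $H^1(N;\mathbb R)$ is \textbf{fibered} if it is represented by a closed form that is nonsingular on $N$ and on $\partial N$. By Thurston \cite{ThN}, the fibered classes form a union of open cones, and the Thurston norm is linear on the closure of each cone. A primitive integral fibered class has a connected fiber $F$ and norm $-\chi(F)$. By Fried \cite{Fried}, the entropy of the monodromy extends to a continuous function on each cone, homogeneous of degree $-1$.

\section{Proof of Theorem \ref{main}}

\begin{proof}
We use Propositions \ref{dich}, \ref{far} and \ref{near} below. Note that $W$ is increasing, $W(x)\le x$, and $|W(cx)-W(x)|\le|\log c|$. All implied constants are universal.

We begin with the lower bound. If $Kh\ge1$, then $nh\ge n/(12g)\ge2W(n/g)-O(1)$. Otherwise $\lambda^K\le e$ and $\epsilon\le24gh$, and Proposition \ref{dich} gives
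\[ \frac{nh}2\,e^{nh/2}\ge\frac{n}{4800\,g}\qquad\text{or}\qquad nh\,e^{nh}\ge\frac{n}{36\,d_{g,n}}. \]
So $nh\ge2W(n/g)-O(1)$ or $nh\ge W(n/d_{g,n})-O(1)$. Since $|\chi(S)|\ge n$, the lower bound follows.

For the upper bound, let $C_1$ be as in Proposition \ref{far}. Proposition \ref{near} covers $n\le2C_1g$. For larger $n$ put $n'=n-C_1g$. In the same way as above, Proposition \ref{far} gives
\[ n'\,l_{g,n}\le\min\{W(n/d_{g,n}),\,2W(n/g)\}+O(1). \]
Part (b) of that proposition is not needed for $g\le3$, since then $W(n)\le2W(n/g)+O(1)$. The display implies $g\,l_{g,n}=O(1)$. As $|\chi(S)|-n'=O(g)$, we are done.
\end{proof}

The lower bounds come from the next two statements. The first is easier, and it already gives the lower bounds in Corollaries \ref{order} and \ref{limit}.

\begin{prop}\label{explicit}
Every pseudo-Anosov map of $S_{g,n}$ satisfies $\epsilon\lambda^{n+K}\ge1$. Consequently
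\[ l_{g,n}\ge\frac{W(2+n/K)}{n+2K}. \]
\end{prop}

\begin{prop}\label{dich}
If $\epsilon^2\lambda^n<10^{-4}$, then there is a divisor $d$ of $g-1$, coprime to $n$, such that $dh\,\lambda^{n+K}\ge1/13$.
\end{prop}

The upper bounds are proved in the appendix.

\begin{prop}\label{far}
There is a constant $C_1\ge1$ such that the following hold whenever $n\ge C_1g$.
\begin{itemize}
\item[(a)] If $d$ divides $g-1$ and is coprime to $n$, then some pseudo-Anosov map of $S_{g,n}$ satisfies $dh\,\lambda^{n-C_1g}\le C_1$.
\item[(b)] If $g\ge4$, then some pseudo-Anosov map of $S_{g,n}$ satisfies $(gh)^2\lambda^{n-C_1g}\le C_1$.
\end{itemize}
\end{prop}

\begin{prop}\label{near}
For every $c>0$ there is $C$ such that $l_{g,n}\le C/g$ whenever $0\le n\le cg$.
\end{prop}

Let $q$ be a short quadrant, of period $k$. By (R2) and (R3) it has finitely many corners up to the action of $f^k$, so there is a least area $A(q)$. Every pair of area at most $A(q)$ is free. For each orbit of short quadrants, fix one diagonal of least area. We call its images under all powers of $f$ the \textbf{chosen diagonals}, and we orient them away from the short point.

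\begin{lem}\label{stair}
Let a chosen diagonal start in $q$ and end at a point $z$ of period $P$ with $m$ prongs. Let $q'$ and $q''$ be the quadrants at $z$ that are adjacent to the quadrant of arrival, across its horizontal and its vertical prong respectively.
\begin{itemize}
\item[(a)] If $m=1$, then $\epsilon\ge1$.
\item[(b)] If $j\ge1$ and $f^j$ sends $q'$ or $q''$ to $q'$, then $\epsilon\lambda^j\ge1$.
\item[(c)] Suppose that $m\ge2$ and $q'$ has period $mP$. Then $\epsilon\lambda^{(m-1)P}\ge1$. Moreover, every diagonal with an end in the orbit of $z$ and with sign opposite to $q$ has area at most $\epsilon^2\lambda^{(m-1)P}A(q)$.
\end{itemize}
\end{lem}

\begin{proof}
List the corners of $q$ as $(a_i,b_i)$, $i\in\Z$, with $a_i$ increasing and $(a_0,b_0)$ the given one. The list is invariant under $f^k$ for some $k\le K$. So consecutive widths, and consecutive heights, differ by a factor of at most $1+\epsilon$.

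By (R1) the pairs $(a_0,b_{-1})$ and $(a_1,b_0)$ are free. Viewing these two rectangles from $z$, we see that
\[ c'=(a_0-a_{-1},\ b_{-1}-b_0),\qquad c''=(a_1-a_0,\ b_0-b_1) \]
are corners of $q'$ and $q''$ respectively, and that $(a_0,b_{-1}-b_0)$ is free for $q'$. Both $c'$ and $c''$ have width at most $\epsilon a_0$ and height at most $\epsilon b_0$. Since $a_{\pm1}b_{\pm1}\ge a_0b_0$, we have
\[ \operatorname{slope}(c')\ge b_0/a_{-1}>b_0/a_1\ge\operatorname{slope}(c''). \]
A corner of $q'$ of smaller slope than $c'$ is lower than $c'$, so by (R1) its width is at least $a_0$. If $m=1$, then $q''=q'$, and this applies to $c''$. In case (b) it applies to the image of $c'$ or $c''$ under $f^j$. This proves (a) and (b).

In case (c), the orbit of $q'$ contains every quadrant on the orbit of $z$ with sign opposite to $q$. Let $J$ be the set of $j\in\Z$ such that $f^j$ sends $q'$ or $q''$ to $q'$. It consists of two distinct residue classes modulo $mP$, both made of multiples of $P$. So its gaps are at most $(m-1)P$, and the first claim follows from (b).

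For $j\in J$, the quadrant $q'$ has a corner of width at most $\epsilon a_0\lambda^j$ and height at most $\epsilon b_0\lambda^{-j}$. Given any corner $(x,y)$ of $q'$, take the largest $j\in J$ with $\epsilon a_0\lambda^j<x$. Then $x\le\epsilon a_0\lambda^{j+(m-1)P}$, and $y\le\epsilon b_0\lambda^{-j}$ by (R1). As $f$ preserves area, the second claim follows.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{explicit}}

\begin{proof}
Put $B=n+K$ and suppose $\epsilon\lambda^B<1$. By Lemma \ref{piece} there is a short point. Take two adjacent quadrants $q,q_1$ there, with $A(q)\le A(q_1)$, and a chosen diagonal in each. Let $z$ be the endpoint of either diagonal, and use the notation of Lemma \ref{stair}.

By (b), the period of $q'$ exceeds $B$. So $z$ is not short, and hence it is singular. By (a), $m\ge3$. The period of $q'$ is $m'P$ for a divisor $m'$ of $m$. If $m'<m$, then $m'\le m-2$, and the period is at most $B$ by \eqref{weight}. So $m'=m$, and (c) gives $(m-1)P>B$. Thus the orbit of $z$ has weight at least $(m-2)P>B/2$.

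By \eqref{weight}, the two endpoints lie in the same orbit. Since $(m-1)P\le2(m-2)P\le2B$, part (c) gives $A(q_1)\le\epsilon^2\lambda^{2B}A(q)<A(q)$, a contradiction.

The last claim follows from $\epsilon\le Kh\lambda^K$.
\end{proof}

Two more lemmas are needed for Proposition \ref{dich}.

\begin{lem}\label{cross}
Suppose $\epsilon\le1$, and let $q,\bar q$ be short quadrants. If $U(\bar q)$ and $V(q)$ meet at distances $\xi,\eta>0$ from their respective origins, then $\epsilon\xi\eta\ge\max\{A(q),A(\bar q)\}$. Consequently, if two chosen diagonals cross, their slopes differ by a factor of at least $\epsilon^{-2}$.
\end{lem}

\begin{proof}
Replacing $f$ by $f^{-1}$ exchanges the two directions, so it is enough to rule out $\epsilon\xi\eta<A(q)$. Let $k$ be the period of $\bar q$, and put $\nu=\lambda^k\le1+\epsilon$ and $q_1=f^k(q)$. Then $U(\bar q)$ also meets $V(q_1)$, in the same manner, at distances $\nu\xi$ and $\eta/\nu$.

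Suppose first that $U(\bar q)$ crosses $V(q)$ towards the side on which $q$ lies. In the coordinates of $q$, the crossing with $V(q_1)$ is at $((\nu-1)\xi,\eta)$, which is inside a free rectangle. The origin of $V(q_1)$ is then at $((\nu-1)\xi,\eta-\eta/\nu)$. So a point of $\cS$ lies inside a free rectangle, which is absurd.

In the other case, follow $U(\bar q)$ backwards from $V(q_1)$. In the coordinates of $q_1$ we meet $V(q)$ at $((\nu-1)\xi,\eta/\nu)$, inside a free rectangle. Following $V(q)$ towards its origin, we find that it meets $U(q_1)$, at distances $(\nu-1)\xi\le\xi$ and $\eta-\eta/\nu<\eta$. At this point $U(q_1)$ crosses towards the side of $q$. The first case now gives a contradiction.

Finally, let chosen diagonals in $q$ and $\bar q$ cross, with slopes $\sigma>\bar\sigma$. By (R4), $U(\bar q)$ meets $V(q)$ with $\xi\le\sqrt{A(\bar q)/\bar\sigma}$ and $\eta\le\sqrt{A(q)\sigma}$. Hence $\epsilon\sqrt{\sigma/\bar\sigma}\ge1$.
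\end{proof}

For a graph embedded in $\Sigma$, a \textbf{boundary cycle} is a boundary component of its regular neighborhood. It is traced by alternately running along an edge and turning to the next half-edge clockwise.

\begin{lem}\label{genus}
Let $e,e'$ be chosen diagonals of the same sign, ending at the same point, and let this point have period at least $M$. If the $2M$ diagonals $f^te$, $f^te'$, $0\le t<M$, are distinct and no two of them cross, then $M\le5K$.
\end{lem}

\begin{proof}
We may assume that the common endpoint is not short and, by symmetry, that the sign is positive. The arcs $f^t(e\cup e')$ are the edges of an embedded graph whose vertices are short points. Let $k$ be the period of the initial quadrant of $e$. If $t+k<M$, then the half-edge $f^te$ is followed clockwise by $f^{t+k}e$. The same holds for $e'$, with its own period.

Call the remaining half-edges exceptional. There are at most $2K$ of them. Turning clockwise from any other half-edge increases $t$. So every vertex has an exceptional half-edge, and every boundary cycle turns from one. Hence there are at most $2K$ vertices and at most $2K$ boundary cycles, and $2-2g\le2K-M+2K$.
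\end{proof}

\noindent\textbf{Proof of Proposition \ref{dich}}

\begin{proof}
Put $T=\lfloor h^{-1}\log(1/\epsilon)\rfloor$ and $T'=T-5K$. The hypothesis gives $Kh\le\epsilon<1/100$ and $2T>n+9/h$. Therefore
\begin{equation}\label{T}
2T'>n+100K,\qquad T'>4/h.
\end{equation}
Index each orbit of chosen diagonals as $e_t=f^te_0$, where $e_0$ has slope in $(\lambda^{-2},1]$. By Lemma \ref{cross}, no two diagonals with indices in $[0,T)$ cross, whether or not they belong to the same orbit.

\step{First} All chosen diagonals end in one orbit $Z$. It consists of unpunctured points with three prongs, and its period $P$ satisfies $T'\le P\le n+K$.

Let $e_0$ end at a point of period $P$ with $m$ prongs. By Lemma \ref{stair}, the quadrants there have period at least $T$, and $m\ge3$. In particular $mP\ge T$. Lemma \ref{genus}, applied to $e_0$ and $e_P$ with $M=5K+1$, shows that $P\le5K$ or $P\ge T'$. In both cases $(m-2)P\ge T-10K>(n+K)/2$. By \eqref{weight}, only one such orbit $Z$ can exist.

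Suppose $P\le5K$. Then $mP\le n+11K<2T$, so the quadrants at $Z$ have period exactly $mP$. Take adjacent short quadrants with $A(q)\le A(q_1)$. Lemma \ref{stair}(c) gives $\epsilon^2\lambda^{mP}\ge1$, and so $mP\ge2T$, a contradiction. Hence $P\ge T'>(n+K)/2$. By \eqref{weight}, each point of $Z$ has weight one and $P\le n+K$.

\step{Second} There is exactly one orbit of short quadrants of each sign.

Consider two different orbits $(e_t)$ and $(e'_t)$ of chosen diagonals. A \emph{coincidence} is a pair $(t,t')\in[0,T')^2$ such that $e_t$ and $e'_{t'}$ end at the same point. There are at least $2T'-P>10K$ coincidences. As $t'-t$ is determined modulo $P$, they form at most two runs of consecutive pairs $(t+i,t'+i)$. One run has length more than $5K$, so the two signs are opposite by Lemma \ref{genus}. Short quadrants exist by Lemma \ref{piece}, and the claim follows.

Thus the short points form one orbit $\cP$, of $r$ points with $m_0\ge2$ prongs each. The short quadrants have period $k=rm_0\le K$. From now on $(e_t)$ is the positive orbit of chosen diagonals and $(e'_t)$ is the negative one.

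\step{Third} There is an arc $\beta=e_t\cup e'_{t'}$ such that $\beta$ and $f^k\beta$ bound a disk $D$ containing exactly one puncture and no point of $Z$.

Let $M$ be the number of coincidences. Each gives an arc $e_t\cup e'_{t'}$, and these arcs are the edges of an embedded graph with vertices in $\cP$. The two ends of an arc have opposite signs. So whenever $\beta$ and $f^k\beta$ are both edges, they form a boundary cycle, which we call a bigon. There are at least $M-2K$ bigons, and hence at most $4K$ other boundary cycles. By Euler's formula, at least $M-r-(2g-2)\ge M-2K$ complementary regions are disks. So at least $M-6K$ bigons bound complementary disks.

The diagonals with indices in $[0,T')$ have $2T'-M$ endpoints, each of weight one. None of them lies inside such a disk, since no chosen diagonal leaves a short point between $\beta$ and $f^k\beta$. Suppose that each such disk had a point of positive weight in its interior, or in the interior of one of the two diagonals that form its side $\beta$. Then the total weight would be at least $2T'-6K>n+K$. So some disk $D$ has no such point. All singularities and punctures inside $D$ have one prong, and $\beta$ has no puncture in its interior.

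The disk $D$ is a geodesic quadrilateral, and $f^k$ changes directions by at most $kh\le\epsilon$. So the two angles at $\cP$ are at most $\epsilon$. The angles at the point $z\in\beta\cap Z$ and at $f^kz$ add up to $3\pi$, with an error of at most $2\epsilon$. By Gauss--Bonnet, $D$ contains exactly one point with one prong.

\step{Fourth} We define $d$ and show that it is coprime to $n$.

Put $\beta_t=f^t\beta$, oriented from its positive end to its negative end, and let $G=\beta_0\cup\dots\cup\beta_{k-1}$. This embedded graph has vertex set $\cP$, with one half-edge in each quadrant. One side of each edge faces the horizontal prongs at both ends, and we call it the $U$-side. The other is the $V$-side. The disk $D$ lies on the $U$-side of $\beta_0$, and its interior misses $G$. Let $\varphi$ be $f$ followed by an isotopy that pushes $\beta_k$ across $D$ to $\beta_0$. Then $\varphi$ permutes the edges of $G$ cyclically and preserves their sides. We read the indices of these edges modulo $k$.

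Let $\Omega^U$ and $\Omega^V$ be the components of $\Sigma\setminus G$ on the two sides of $\beta_0$. Let $N(\Omega)$ be the number of punctures in a component $\Omega$. The complementary regions of $f(G)$ are obtained from those of $G$ by moving $D$ from $\Omega^U$ to $\Omega^V$. Hence
\begin{equation}\label{flux}
N(\Omega)=N(\varphi\Omega)-[\varphi\Omega=\Omega^U]+[\varphi\Omega=\Omega^V],
\end{equation}
where a bracket is $1$ if its condition holds and $0$ otherwise. Summing over a $\varphi$-orbit shows that $\Omega^U$ and $\Omega^V$ lie in the same orbit. Every component borders an edge, so there is only one orbit. Let $d$ be its length, and write $\Omega_i=\varphi^i\Omega^V$ for $i\in\Z/d$, and $\Omega^U=\Omega_w$.

The edge $\beta_t$ has $\Omega_t$ on its $V$-side and $\Omega_{t+w}$ on its $U$-side. Since $\Sigma\setminus\cP$ is connected, $w$ is coprime to $d$. Two adjacent half-edges at a vertex face each other with sides of the same type, so their indices are congruent modulo $d$. As $\beta_0$ and $\beta_r$ start at the same vertex, $d$ divides $r$.

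Now apply \eqref{flux} to $\Omega_{i-1}$, multiply by $i$ and sum. This gives $\sum_iN(\Omega_i)\equiv-w\pmod d$. The number of punctures on $G$ is $0$ or $r$. So $n\equiv-w\pmod d$, and $n$ is coprime to $d$.

\step{Fifth} Each $\Omega_i$ is an annulus, and $d$ divides $g-1$.

Let $\cB$ be a regular neighborhood of $G$. After an isotopy, $\varphi$ preserves $\cB$ and $\varphi^k$ is the identity on $\cB$. Each boundary cycle of $G$ runs along $U$-sides only or along $V$-sides only, and each $\Omega_i$ has boundary cycles of both types. So $\chi(\Omega_i)\le0$. All vertices have valence $2m_0\ge4$, so $\cB$ is large, with $\chi(\cB)=r(1-m_0)$.

Suppose $\chi(\Omega_i)<0$. By Lemma \ref{piece}, some $\varphi^j$ with $j\le K$ can be made the identity on a large subsurface $Y_0$ disjoint from $\cB$. By Lemma \ref{index}, $f^j$ has a fixed point of negative index. This point is short, so $k$ divides $j$. Then $\varphi^j$ is the identity on $\cB\cup Y_0$, and the negative indices of $f^j$ add up to less than $\chi(\cB)$. But they add up to exactly $r(1-m_0)$, a contradiction.

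So $\Omega_i$ is an annulus. Its $V$-boundary runs once along each $\beta_t$ with $t\equiv i\pmod d$, and its $U$-boundary does the same for $t\equiv i-w$. Both follow the orientations of the edges. Thus $\Sigma$ is a necklace formed by $d$ annuli and $d$ homeomorphic components of $\cB$, each with two boundary curves. If these components have genus $g_0$, then $g-1=dg_0$. The oriented cores of the annuli all have the same homology class $c$.

\step{Sixth} The map $f^k$ is isotopic in $\Sigma$ to the product of the $\kappa$-th powers of the Dehn twists about the $d$ cores, for some $\kappa\ne0$.

The map $\varphi^k$ is the identity on $\cB$, and $\varphi$ permutes the annuli cyclically. So only $\kappa\ne0$ needs proof. Let $\beta_u$ follow $\beta_0$ along its $V$-cycle, and let $\beta_v$ follow $\beta_0$ along its $U$-cycle. Then $u\not\equiv v\pmod k$, because the valence is at least four. Each boundary circle of $\Omega_0$ has $k/d$ edges, and $\varphi^d$ rotates the two circles by $u^*$ and $v^*$ edges, where $uu^*\equiv vv^*\equiv d\pmod k$. Hence $u^*\not\equiv v^*\pmod{k/d}$. Since $\varphi^k=(\varphi^d)^{k/d}$, we get $\kappa\equiv\pm(u^*-v^*)\not\equiv0\pmod{k/d}$.

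\step{Seventh} We show that $dh\lambda^P\ge1/13$.

Let $z_t$ be the endpoint of $e_t$, and shift the indices so that $z_0\in\beta_0$. Consider the $1$-cycle
\[ \Gamma=\sum_{t=0}^{k-1}(e_t-e_{t+P}). \]
Let $C$ be the union of the $V$-boundary curves of a thin neighborhood of $G$, so that $[C]=dc$. The curves $f(C)$ are obtained from $C$ by a push across $\beta_0$ and $D$. This push passes over $z_0$ once, and over no other point of $Z\cup\cP$. So the algebraic intersection numbers satisfy
\[ \langle e_t,C\rangle=\langle e_{t+1},f(C)\rangle=\langle e_{t+1},C\rangle\pm[z_{t+1}=z_0]. \]
Hence $\langle e_t-e_{t+P},C\rangle=\pm1$, with a sign independent of $t$, and $|\langle\Gamma,c\rangle|=k/d$. Put $i=\lfloor1/(kh)\rfloor\ge100$. By the sixth step,
\begin{equation}\label{int}
|\langle f^{ik}\Gamma,\Gamma\rangle|=i\,|\kappa|\,d\,\langle\Gamma,c\rangle^2\ge ik^2/d.
\end{equation}

We now bound this number from above. By \eqref{T} we have $(i+1)k<T'\le P$, so the two cycles share no diagonal and no point of $Z$. Each cycle passes $m_0$ times through each point of $\cP$. So these points contribute at most $rm_0^2=k^2/r\le k^2/d$. It remains to count crossings of diagonals.

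We claim that for $s\ge k$, the diagonal $e_s$ crosses $e_0\cup\dots\cup e_{k-1}$ at most $2\lambda^s$ times. Let $e_0$ have width $a$ and height $b$, and let $q_t$ be the initial quadrant of $e_t$. By (R4), each crossing with $e_t$ gives a segment of $U(q_s)$, within its initial length $a\lambda^s$, that traverses the rectangle of $e_t$. This segment has length at least $a$, and it either starts or ends on $V(q_t)$.

Take two segments of the same kind, belonging to $t$ and $t'$, and suppose that their points on $V(q_t)$ and $V(q_{t'})$ are less than $a$ apart along $U(q_s)$. After exchanging $t$ and $t'$ if necessary, $V(q_{t'})$ passes through the rectangle of $e_t$, with its origin in the direction of $U(q_t)$. The origin is not in that rectangle. So $V(q_{t'})$ meets $U(q_t)$ with $\xi<a$ and $\eta<b$, contrary to Lemma \ref{cross}. Hence there are at most $\lambda^s$ segments of each kind, which proves the claim.

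Diagonals $e_t$ whose indices differ by less than $T$ do not cross. So the only crossings are between the index blocks $[0,k)$ and $[P+ik,P+ik+k)$, and between the blocks $[ik,ik+k)$ and $[P,P+k)$. By the claim, there are at most $4k\lambda^{P+ik+k}\le12k\lambda^P$ of them. Comparing with \eqref{int} gives $(i-1)k/d\le12\lambda^P$. Since $(i-1)kh\ge0.98$, we get $dh\lambda^P\ge1/13$. As $P\le n+K$, the proof is complete.
\end{proof}

Theorem \ref{main} does not determine the bounded term. For $n=0$, its behavior as $g\to\infty$ is the subject of McMullen's question \cite{McM}, which we do not address. For fixed genus the analogous problem is the following.

\begin{question}
For fixed $g\ge2$, what are the limit points of $n\,l_{g,n}-W(n)$ as $n\to\infty$?
\end{question}

\appendix
\section{The upper bounds}

Producing small dilatations from a fibered cone is a method of McMullen \cite{McM}, which Kin and Takasawa \cite{KT} applied near the boundary of the cone. The idea of adjusting the genus by adding a surface of genus two is taken from Yazdi \cite{Y2}.

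Let $X$ be the once-punctured torus or the closed surface of genus two, and consider an oriented $X$-bundle over the circle. We call its fibers \textbf{levels}. Remove nonseparating simple closed curves $\gamma_1,\dots,\gamma_r$ that lie in distinct levels, and call the result $N$. We always assume that cyclically consecutive curves fill a level between them, when they are pushed into it. If $r=1$, this refers to the two copies of $\gamma_1$ pushed from above and from below.

For $\alpha\in H^1(N;\mathbb R)$, let $k_i$ be the value of $\alpha$ on a parallel copy of $\gamma_i$ in its level. We only consider classes with all $k_i>0$. If $\alpha$ is integral, let $d_i$ be the greatest common divisor of $k_i$ and the value of $\alpha$ on the meridian of $\gamma_i$. If $\alpha$ is also primitive and fibered, then its fiber has $d_i$ punctures along $\gamma_i$. Their slope meets the parallel copy $k_i/d_i$ times.

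\begin{lem}\label{pA}
Let $\alpha$ be a primitive fibered class. Its monodromy is pseudo-Anosov, so $N$ is hyperbolic. The monodromy remains pseudo-Anosov after filling in the punctures along any collection of curves $\gamma_i$ with $k_i/d_i\ge2$.
\end{lem}

\begin{proof}
Cut the filled manifold along levels into blocks $Y_i$, one for each curve. Let $\mathcal A_i\subset X$ be an annulus around $\gamma_i$, with complement $X_i$. Then $Y_i$ is the union of $X_i\times I$ and a piece $Q_i$, glued along the two \emph{walls} $\partial\mathcal A_i\times I$. The piece $Q_i$ is Seifert fibered over a disk with one puncture, or with one cone point of order $k_i/d_i\ge2$.

In the universal cover of $Q_i$, the lifts of the walls alternate with the lifts of $\mathcal A_i\times\partial I$. They are arranged in a line, or in a cycle containing at least four walls. So two lifted walls are joined by at most one lift of $\mathcal A_i\times\partial I$.

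Consider the tree dual to the lifted walls in the universal cover of $Y_i$. The levels are $\pi_1$-injective, and each lift of $X\times\partial I$ spans a subtree. By the last paragraph, two different lifts cannot share two edges at a vertex of type $Q_i$. So an element of $\pi_1Y_i$ that stabilizes two different lifts has no axis in this tree. It is therefore homotopic off $\gamma_i$ in both lifts.

Suppose that the monodromy is not pseudo-Anosov. Then a power of it fixes a nontrivial, nonperipheral conjugacy class $\delta$ of the fiber. This gives a subgroup $H\cong\Z^2$ with $H\cap\ker\alpha=\langle\delta\rangle$. Let $H$ act on the tree dual to the levels along which we cut. Either $H$ fixes a vertex, or a nontrivial element of $H$ fixes a line pointwise.

In the second case this element lies in a level, where it is homotopic off each of two filling curves. So it is a power of the loop around the puncture of $X$. That loop lies in $\ker\alpha$ and is peripheral in the fiber. Hence $\delta$ is peripheral, a contradiction.

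In the first case $H$ lies in some $\pi_1Y_i$, and it acts on the tree dual to the walls. No nontrivial element fixes two edges at a vertex of type $X_i$, because $\chi(X_i)<0$. So $H$ fixes a vertex, which must correspond to an unfilled piece $Q_i$. Again $\delta$ is peripheral.
\end{proof}

If $X$ is the punctured torus, its puncture traces a closed curve $L$. Every class $\alpha$ vanishes on the loop around the puncture, so $\alpha(L)$ is defined.

\begin{lem}\label{torus}
Let $X$ be the punctured torus. If all $k_i>0$ and $n=\alpha(L)>0$, then $\alpha$ is fibered. If $\alpha$ is also primitive and integral, then its fiber has $n$ punctures along $L$, and its genus $g$ satisfies $2g-2=\sum(k_i-d_i)$.
\end{lem}

\begin{proof}
Put $L$ back. We may take the monodromy of the torus bundle to be linear and the $\gamma_i$ to be straight. Each block is then the product of a pair of pants and a circle, where the circle acts by translation along $\gamma_i$.

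Represent $\alpha$ by a closed form that is translation invariant near the levels between the blocks, and average it over the circle action in each block. The result is nonsingular, since it is positive along the circles. Let $\theta$ be the coordinate on the base circle. Adding a form $\psi(\theta)\,d\theta$ with $\int\psi=0$, we can also make it positive along $L$. So $\alpha$ is fibered.

In the integral case, the fiber meets the $i$-th block in a $k_i$-fold cover of a pair of pants. Hence $2-2g-\sum d_i=-\sum k_i$.
\end{proof}

To estimate dilatations, let $\alpha$ be a primitive fibered class with dilatation $\lambda$. The group $\pi_1N$ acts on the universal cover of the fiber by lifts of powers of the monodromy. So it acts on the completed leaf space of each invariant foliation, with the metric given by the transverse measure. For one of the two foliations, an element $x$ multiplies distances by $\lambda^{\alpha(x)}$.

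Let $t\in\pi_1N$ have $\alpha(t)=n>0$. By the contraction principle, $t$ fixes a point $o$. Put $E(x)=\operatorname{dist}(o,xo)$. Then $E(t)=0$ and
\begin{equation}\label{E1}
E(xy)\le E(x)+\lambda^{\alpha(x)}E(y),\qquad E(x^{-1})=\lambda^{-\alpha(x)}E(x),\qquad E(txt^{-1})=\lambda^nE(x).
\end{equation}
If $\mu$ commutes with $a$, then $\lambda^{\alpha(a)}E(\mu)=\operatorname{dist}(ao,\mu ao)$. The triangle inequality gives
\begin{equation}\label{E2}
(\lambda^{\alpha(a)}-1)E(\mu)\le(1+\lambda^{\alpha(\mu)})E(a).
\end{equation}
The function $E$ cannot vanish on a generating set, since a nonperipheral closed curve in the fiber has positive transverse measure.

\medskip
\noindent\textbf{Proof of Proposition \ref{far}}

\begin{proof}
Let $X$ be the punctured torus, and let $a,b$ be a basis of $\pi_1X$ such that $[a,b]=aba^{-1}b^{-1}$ is the loop around the puncture. The block obtained by removing a curve parallel to $a$ has fundamental group $\langle a,b,\mu\mid[a,\mu]\rangle$, where $\mu$ is a meridian. Its bottom has the basis $(a,b)$, and its top has the basis $(a,b\mu)$.

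(a) Put $p=(g-1)/d$ and $m=2p+1$. Take one block, and write $b_1=b\mu$ and $y=b_1^2a^{-1}$. Glue the bottom to the top, with stable letter $t$, so that
\[ tat^{-1}=y^{-1}b_1y^{p+1},\qquad tbt^{-1}=y. \]
The right sides form a basis of the top, and their commutator is $[a,b_1]=[a,b]$. So the gluing is induced by an orientation preserving homeomorphism, and $t$ represents $L$. The exponent sum of $b_1$ in the first word is $m\ne0$, so the filling assumption holds. Define
\[ \alpha(a)=dm,\qquad\alpha(b)=d,\qquad\alpha(\mu)=dp,\qquad\alpha(t)=n. \]
Then $\alpha(y)=d$, so the relations are respected. The class $\alpha$ is primitive because $d$ is coprime to $n$. We have $k_1=dm\le3g$ and $d_1=d$. By Lemma \ref{torus}, $\alpha$ is fibered and its fiber has genus $dp+1=g$.

Let $E_0=\max\{E(a),E(b)\}$. By \eqref{E2}, each of $E(a)$, $E(b)$, $E(\mu)$ is at most $2\lambda^{k_1}E_0/(\lambda^{k_1}-1)$. In particular $E_0>0$. The two gluing words have length $O(m)$ in $a,b,\mu$, and $\alpha$ is $O(g)$ on all their initial segments. So \eqref{E1} gives
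\[ \lambda^n\le\frac{O(m)\,\lambda^{O(g)}}{\lambda^{k_1}-1}\le\frac{O(1)\,\lambda^{O(g)}}{dh}. \]
Now fill in the punctures along $\gamma_1$. Since $k_1/d_1=m\ge3$, Lemma \ref{pA} gives a pseudo-Anosov map of $S_{g,n}$, and its dilatation is no larger.

(b) Stack two blocks, with the first curve parallel to $a$ and the second parallel to $b_1=b\mu_1$. The top has the basis $(a_1,b_1)$, where $a_1=a\mu_2$. The meridians satisfy $[a,\mu_1]=[b_1,\mu_2]=1$. Glue by the elliptic involution:
\[ tat^{-1}=wa_1^{-1}w^{-1},\qquad tbt^{-1}=wb_1^{-1}w^{-1},\qquad w=b_1a_1. \]
Again $t$ commutes with $[a,b]$, and the filling assumption holds. For real $x,y,n>0$ define a class $\alpha_{x,y,n}$ by
\[ a\mapsto x,\qquad b\mapsto-y,\qquad\mu_1\mapsto2y,\qquad\mu_2\mapsto-2x,\qquad t\mapsto n. \]
It has $k_1=x$ and $k_2=y$, so it is fibered by Lemma \ref{torus}.

For $g\ge4$, take $(x,y)=(g-1,g+1)$ if $g$ is even, and $(x,y)=(g-2,g+2)$ if $g$ is odd. These numbers are odd, coprime and at least $3$. So for every integer $n\ge1$ the class is primitive, $d_1=d_2=1$, and the fiber has genus $(x+y)/2=g$.

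Define $E_0$ as before. Applying \eqref{E2} first to $\mu_1$ and then to $\mu_2$, we see that $E$ is at most
\[ \frac{O(1)\,\lambda^{O(g)}E_0}{(\lambda^x-1)(\lambda^y-1)} \]
on each of $a,b,\mu_1,\mu_2$. So $E_0>0$, and \eqref{E1} gives $\lambda^n(gh)^2\le O(1)\lambda^{O(g)}$. Fill in the punctures along $\gamma_1$ and $\gamma_2$, using Lemma \ref{pA}.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{near}}

\begin{proof}
We first treat the case in which $n$ is small compared with $g$. Let $X$ be closed of genus two, and take the bundle $X\times S^1$. Let $\gamma_1,\gamma_2$ be homologous nonseparating curves that fill $X$. For instance, $\gamma_2$ can be the image of $\gamma_1$ under a high power of a pseudo-Anosov map that acts trivially on homology \cite{ThS}.

We use four integral classes on $N$. The class $\tau$ is dual to a level. The classes $\omega_1,\omega_2$ are pulled back from part of a basis of $H^1(X;\Z)$, with $\omega_1(\gamma_i)=1$ and $\omega_2(\gamma_i)=0$. The class $\nu$ is dual to a $2$-chain bounded by $\gamma_1-\gamma_2$, so it is $\pm1$ on the two meridians. Subtracting a class pulled back from $X$, we arrange that $\nu$ vanishes on one level, and hence on the parallel copies of both curves.

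Represent these classes by closed forms that are invariant under rotation along $\gamma_i$ near each $\gamma_i$, with $d\theta$ representing $\tau$. There is an integer $s_0$ such that
\begin{equation}\label{box}
\omega_1+u\,\omega_2+v\,\nu+\sigma\tau\qquad(0\le u,v\le1,\ \ \sigma\ge s_0)
\end{equation}
is always nonsingular. Indeed, near $\gamma_i$ this form is positive in the direction of $\gamma_i$, and elsewhere the last term dominates. By connectedness the classes \eqref{box} lie in one fibered cone, and $\tau$ lies in its closure.

Put $d=\max\{n,1\}$. For a multiple $k\ge2d$ of $d$ and an integer $s\ge s_0k$, consider
\[ \alpha=k\omega_1+\omega_2+d\nu+s\tau. \]
This class is primitive and fibered, with $k_1=k_2=k$ and $d_1=d_2=d$. The genus $g(s)$ of its fiber satisfies $2g(s)-2+2d=\|\alpha\|$. So $g(s_0k)\le C_2k$ for a universal constant $C_2$. By linearity, $\|\tau\|=2(g(s+1)-g(s))$ is an even integer. It is positive since $N$ is hyperbolic, and it is at most $2$ since $\tau$ is dual to $X$. Hence $g(s+1)=g(s)+1$.

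Suppose $2C_2d\le g$. Let $k$ be the largest multiple of $d$ with $C_2k\le g$. Then $k\ge2d$ and $k\ge g/(2C_2)$. We can choose $s$ with $g(s)=g$ and $s_0\le s/k\le s_0+2C_2$. So $\alpha/k$ lies in a fixed compact subset of the cone, and by Section \ref{cones} the entropy of $\alpha$ is $O(1/g)$. Fill in the punctures along $\gamma_2$, and also those along $\gamma_1$ if $n=0$. By Lemma \ref{pA}, $l_{g,n}=O(1/g)$.

Next suppose that $g\ge4$ and $g/(2C_2)\le n\le cg$. Use the class $\alpha_{x,y,n}$ from the proof of Proposition \ref{far}(b). The class $\alpha_{x,y,n}/g$ lies in a compact set of fibered classes that depends only on $c$. So $l_{g,n}\le C/g$ in this range too. Only finitely many pairs $(g,n)$ remain, and we enlarge $C$ to cover them.
\end{proof}

\end{document}
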